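# Private Dynamic Programming Need Not Pay for the Horizon

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

This article determines, up to logarithmic factors, how accurately the optimal values of a Markov decision process can be released under differential privacy. Suppose the process has $n$ states, and no policy visits any one state more than $\kappa$ times in expectation. We construct an $\epsilon$-differentially private mechanism that releases all $n$ optimal values with maximum error $O(\kappa\log^5 n/\epsilon)$. The costs are confidential, and the transition probabilities may be confidential as well. For confidential costs, error $\Omega(\kappa/\epsilon)$ is unavoidable for every terminating transition structure. A finite-horizon process has $\kappa=1$, so the error is polylogarithmic, whereas perturbing the input incurs error proportional to the horizon. The same guarantee covers log-partition functions of layered models and single-source shortest-path distances. The mechanism is not computationally efficient.

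---

## Media Summary

A planner who makes a long sequence of decisions needs to know the best achievable cost from every situation that may arise. These numbers are often computed from confidential records. If noise is added to the records, the planner exploits the noise at every step, and the error grows with the length of the plan. This article shows that the growth can be avoided. The price of privacy is set by how often a plan can return to the same situation, and hardly at all by how long the plan is.

---

## 1. Introduction

Routing, inventory control, treatment planning and reinforcement learning rest on one computation. The value of a state is the smallest, over the available actions, of the immediate cost plus the expected value of the next state. The costs and transition probabilities in this recursion are often derived from the behavior of individuals, and a published table of values can disclose them.

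Two features make the table hard to protect. A single cost may influence the value of every state, and the set of states that it influences depends on the optimal policy, which is itself confidential. Work on private decision processes has mostly perturbed the model or its sufficient statistics before planning. This has been done for transitions (Gohari et al., 2020), for rewards (Benvenuti et al., 2024), and for empirical counts (Qiao & Wang, 2023; Vietri et al., 2020). Balle et al. (2016) treat the evaluation of a fixed policy. To our knowledge, every existing guarantee for the optimal values of a general finite-horizon process exceeds the sensitivity of a single value by a factor polynomial in the horizon or in the number of states.

The gap is visible even without random transitions, where the values are shortest-path distances to a fixed vertex. Polylogarithmic error is known for a path (Chan et al., 2011; Dwork et al., 2010) and for a tree (Sealfon, 2016), because there the routes are public. For general graphs, the best bounds come from algorithms for all pairs of vertices. Following Chen et al. (2023), these now stand at $n^{1/3+o(1)}/\epsilon$ under approximate privacy (Fan et al., 2026) and $\tilde O(\sqrt n/\epsilon)$ under pure privacy (Tofighi Mohammadi & Ebrahimi, 2026). Fan et al. (2026) ask how much error is caused by the confidentiality of the optimal routes, and they leave the single-source case open.

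This article answers that question for Markov decision processes in general. A confidential optimal policy costs only logarithmic factors, even when transitions are random and are themselves confidential. The full table of values can be released almost as accurately as its most sensitive entry.

## 2. Optimal Values Have Low Sensitivity

Fix a public set $\mathcal S$ of $n\ge2$ states, each with a public, finite, nonempty set of actions. A *model* $M=(c,p)$ assigns to action $a$ at state $s$ a cost $c(s,a)\ge0$ and a nonnegative vector $p(\cdot\mid s,a)$ on $\mathcal S$ of total mass at most one. The missing mass is the probability of termination. The *value* $V(s)=V_M(s)$ is the least expected total cost from $s$, over policies that terminate with probability one. It satisfies the Bellman equation

$$V(s)=\min_a\Big\{c(s,a)+\sum_{s'}p(s'\mid s,a)V(s')\Big\}.\tag{2.1}$$

**Definition 1 (Visit bound).** *A model has visit bound $\kappa\ge1$ if at least one of the following holds.*

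1. *Under every deterministic stationary policy and from every start, the expected number of visits to each state is at most $\kappa$.*
2. *The model is deterministic: each action either terminates or moves to a fixed state, and termination is reachable from every state.*

In a finite-horizon process the stage is part of the state, so $\kappa=1$. A process with discount factor $\gamma$ has $\kappa\le1/(1-\gamma)$. Case 2 covers graphs with cycles, again with $\kappa=1$.

We use a classical fact (Bertsekas & Tsitsiklis, 1991; Veinott, 1969). In case 1, for arbitrary real costs, (2.1) has a unique solution, and one deterministic stationary policy is optimal among all policies from every start. Taking cost $-1$ at one state and $0$ elsewhere shows that the visit bound extends to randomized policies. In case 2, a shortest-path tree is an optimal policy that never revisits a state.

The confidential model belongs to a public class $\mathcal M$. All its members have visit bound $\kappa$ and satisfy $V_M\le B$, where $B\in(0,\infty]$ is public. With the convention $\infty\cdot0=0$, put

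$$d_{s,a}=|c(s,a)-c'(s,a)|+B\,\|p(\cdot\mid s,a)-p'(\cdot\mid s,a)\|_1,\qquad d(M,M')=\sum_{s,a}d_{s,a}.$$

**Definition 2 (Differential privacy; Dwork et al., 2006).** *A mechanism $\mathcal A$ is $\epsilon$-differentially private on $\mathcal M$ if, for all $M,M'\in\mathcal M$ with $d(M,M')<\infty$ and all measurable $E$,*

$$P(\mathcal A(M)\in E)\le e^{\epsilon\,d(M,M')}P(\mathcal A(M')\in E).$$

When $B=\infty$, the transitions are public, the costs may be unbounded, and Definition 2 is Sealfon's (2016) privacy for weights. When $B<\infty$, the transitions are protected too. Lemma 1 below shows that each value changes by at most $\kappa\,d(M,M')$. One value can therefore be released with error of order $\kappa/\epsilon$.

We rely on three standard tools.

- Adding Laplace noise of scale $D/\eta$ to a vector whose $\ell_1$ change is at most $D\,d(M,M')$ is $\eta$-differentially private.
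- If a score changes by at most $D\,d(M,M')$, sampling with density proportional to $\exp(\theta\cdot\text{score})$ is $2\theta D$-differentially private. Among $N$ candidates, the sampled score is within $(\ln N+L)/\theta$ of the maximum, except with probability $e^{-L}$ (McSherry & Talwar, 2007).
- Privacy parameters add under adaptive composition.

## 3. How Noise Accumulates Along a Plan

Consider $H$ stages, each with two actions that lead to the next stage and have costs $1$ and $1+g$. Suppose every cost is released with independent Laplace noise of scale $1/\epsilon$, and (2.1) is solved with the noisy costs. The minimum of two independent noise terms has mean $-3/(4\epsilon)$. When $g=0$, the computed value of the first stage therefore has bias $-3H/(4\epsilon)$. As $g\to\infty$, the bias vanishes, so no fixed correction removes it.

Perturbing the values directly does no better. The last stage affects all $H$ values, so the Laplace scale must be $H/\epsilon$.

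This example has an easy remedy: take the minimum at each stage before adding noise, and release sums over dyadic blocks of stages. The remedy works because every policy passes through the same states in the same order. In a general process, the states through which many optimal trajectories pass are confidential. The trajectories also split at random, so the blocks have no tree to follow. The mechanism has to find a replacement for the dyadic blocks, and has to do so privately.

## 4. Private Values From Congested Routings

The mechanism maintains a public vector $u$ that is, with high probability, an upper bound on $V$. A trajectory may *exit* at any state $s$ by paying $u(s)$. If many trajectories can reach accurate exits without crowding through any one state, then their total cost has low sensitivity and can be used to make further exits accurate.

Three ingredients have precedents. Capacities were used to control sensitivity by Kasiviswanathan et al. (2013), and for distances by Tofighi Mohammadi and Ebrahimi (2026), who score a whole vector of corrections with a multicommodity flow. Fan et al. (2026) privately select heavily used edges, one at a time. Ghazi et al. (2021) repeatedly correct a shrinking set of inaccurate answers. Here a whole set of exits is selected at once, and a theorem from voting theory guarantees that a small set suffices.

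### 4.1. Routings and Their Stability

Let $u\in[0,B]^{\mathcal S}$ be finite. A *routing* of $b\in\mathbb R^{\mathcal S}$ consists of action masses $f(s,a)\ge0$ and exit masses $e(s)\ge0$ such that

$$f(s)+e(s)\ \ge\ b(s)+\sum_{s',a}f(s',a)\,p(s\mid s',a)\qquad\text{for all }s.\tag{4.1}$$

Here $f(s)=\sum_af(s,a)$ is the *load* at $s$. The cost of the routing is $\sum_{s,a}f(s,a)c(s,a)+\langle e,u\rangle$.

Let $\Phi_\Lambda(b;u)$ be the least cost of a routing of $b$ whose loads are all at most $\Lambda$. This linear program is feasible, since $f=0$ and $e=b_+$ is a routing. Its objective is nonnegative, so the minimum is attained.

**Lemma 1.** *Let $(f,e)$ be a routing of $b$ in $M$.*

*(a) If $u\ge V$, its cost is at least $\langle b,V\rangle$.*

*(b) If $d(M,M')<\infty$, there is a routing $(f,e')$ of $b$ in $M'$ whose cost is larger by at most $\sum_{s,a}f(s,a)d_{s,a}$. Consequently, $\Phi_\Lambda(b;u)$ changes by at most $\Lambda\,d(M,M')$, and $V(s)$ changes by at most $\kappa\,d(M,M')$.*

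*(c) If $b\ge0$, there is a stationary rule, randomizing at each state among the actions and exiting, with two properties. From any start, it visits each state at most $\kappa$ times in expectation. Started from the measure $b$, its expected action and exit counts are at most $f$ and $e$.*

*Proof.* (a) By (2.1), $c(s,a)\ge V(s)-\sum_{s'}p(s'\mid s,a)V(s')$. The cost is thus at least

$$\sum_sV(s)\Big[f(s)+e(s)-\sum_{s',a}f(s',a)p(s\mid s',a)\Big].$$

Since $V\ge0$, (4.1) bounds this below by $\langle b,V\rangle$.

(b) Put $e'(s)=e(s)+\sum_{s',a}f(s',a)\,|p'(s\mid s',a)-p(s\mid s',a)|$. Then (4.1) holds in $M'$, and each added unit of exit mass costs at most $B$. This gives the cost bound, and the claim for $\Phi_\Lambda$ follows from $f(s,a)\le\Lambda$.

For the values, take $u=V_{M'}$. The expected action counts of the optimal policy of $M$ from $s$ route a unit mass at $s$, with loads at most $\kappa$ and cost $V_M(s)$. Transfer this routing to $M'$ and apply (a) there to get $V_{M'}(s)\le V_M(s)+\kappa\,d(M,M')$. Now exchange the two models.

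(c) In the deterministic case, first cancel all directed cycles in the support of $f$. This only decreases $f$, and it preserves (4.1).

Put $w(s)=f(s)+e(s)$. At $s$, take action $a$ with probability $f(s,a)/w(s)$ and exit otherwise. If $w(s)=0$, exit. Let $K$ be the resulting substochastic transition matrix. Then (4.1) reads $w\ge b+K^\top w$, so by induction $\sum_{j\ge0}(K^\top)^jb\le w$. This proves the bound on the counts.

In case 1 of Definition 1, $K$ is dominated entrywise by the transition matrix of a randomized stationary policy, which gives the visit bound. In case 2, the support of $K$ is acyclic. ∎

The expected counts of the rule in (c), started from any measure $b'\ge0$, form a routing of $b'$. They depend linearly on $b'$.

### 4.2. Choosing and Pricing Exits

A trajectory ranks the states by the order in which it first reaches them. We seek a small set of states that no other state precedes on too many trajectories. In voting theory, such a set is an approximately stable committee. The next lemma is due, with a better constant, to Jiang et al. (2020). Appendix A gives their argument in the form that we need.

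**Lemma 2 (Jiang et al., 2020).** *Let $\nu$ be a measure of total mass at most $t$ on finite sequences of states, and let $x>0$. There is a set $C$ with $|C|\le24t/x$ such that, for every state $j\notin C$, the sequences that visit $j$ with no earlier visit to $C$ have mass at most $x$.*

Once exits have been chosen, they must be priced. The prices should be small on average, yet none may fall below the true value, because a single underpriced exit could attract every trajectory.

**Lemma 3 (Pricing).** *Let $u\in[0,B]^{\mathcal S}$, $\Lambda>0$, $\eta>0$, $L\ge1$ and $\lambda\ge0$ be public, where $\lambda$ has at most $m$ nonzero entries and $m\ge1$. Put $\theta=\eta/(4\Lambda)$. There is an $\eta$-differentially private mechanism that returns $u'$ with $0\le u'\le u$. If $u\ge V$, then with probability at least $1-(n+1)e^{-L}$,*

$$u'\ge V\qquad\text{and}\qquad\langle\lambda,u'\rangle\le\Phi_\Lambda(\lambda;u)+5mL/\theta.$$

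*Proof.* Let $C$ be the support of $\lambda$. If $C$ is empty, return $u$. Otherwise, call a family of routings *admissible* if it contains, for each $i\in C$, one routing of mass $\lambda_i$ at $i$, and if the summed loads are at most $\Lambda$. Write $\gamma_i$ for the cost of the $i$th routing. For $y\in\mathbb R^C$, define

$$\psi(y)=\min_{\text{admissible families}}\ \sum_{i\in C}\max\{y_i,\ 2\gamma_i-y_i\}.\tag{4.2}$$

The objective is jointly convex in $y$ and the routings, so $\psi$ is convex. Since $\gamma_i\ge0$, we have $\psi(y)\ge\|y\|_1$. Draw $y$ with density proportional to $e^{-\theta\psi(y)}$, and set

$$u'(i)=\min\big\{u(i),\ (y_i+L/\theta)_+/\lambda_i\big\}\quad(i\in C),\qquad u'(i)=u(i)\quad(i\notin C).$$

*Privacy.* Apply Lemma 1(b) to each routing in an admissible family. The costs increase by at most $\Lambda\,d(M,M')$ in total. Each summand of (4.2) is nondecreasing and 2-Lipschitz in $\gamma_i$, so $\psi(y)$ changes by at most $2\Lambda\,d(M,M')$. The privacy parameter is $4\theta\Lambda=\eta$.

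*No price is too low.* By Lemma 1(a), $\gamma_i\ge\lambda_iV(i)$ for every admissible family. Fix all coordinates other than $y_i$. On the half-line $y_i\le\lambda_iV(i)$, the $i$th summand equals $2\gamma_i-y_i$ for every family. There $\psi$ equals a constant minus $y_i$, and the conditional density is proportional to $e^{\theta y_i}$. Therefore

$$P\big(y_i<\lambda_iV(i)-L/\theta\big)\le e^{-L}.$$

Except with probability $ne^{-L}$, we have $y_i+L/\theta\ge\lambda_iV(i)\ge0$ for all $i\in C$, and hence $u'\ge V$.

*The total price is small.* Apply Lemma 1(c) to a routing that attains $\Phi_\Lambda(\lambda;u)$, and start the rule separately from each $i\in C$ with mass $\lambda_i$. This gives an admissible family. Its cost vector $y^0$ satisfies $\psi(y^0)\le\sum_iy_i^0\le\Phi_\Lambda(\lambda;u)$.

By convexity, $\tfrac12(\psi(y)-\psi(y^0))\ge\psi(\tfrac{y+y^0}2)-\psi(y^0)$. A change of variables then gives

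$$\int e^{-\theta(\psi(y)-\psi(y^0))/2}\,dy\ \le\ 2^{m}\int e^{-\theta(\psi(y)-\psi(y^0))}\,dy.$$

That is, $\mathbb E\,e^{\theta(\psi(y)-\psi(y^0))/2}\le2^m$. By Markov's inequality, $\psi(y)\le\psi(y^0)+2(m\ln2+L)/\theta$ except with probability $e^{-L}$. When none of the exceptional events occurs,

$$\langle\lambda,u'\rangle\le\sum_iy_i+\frac{mL}\theta\le\psi(y)+\frac{mL}\theta\le\Phi_\Lambda(\lambda;u)+\frac{5mL}\theta.\qquad∎$$

### 4.3. The Mechanism and Its Accuracy

Fix $\epsilon>0$ and a failure probability $\beta\in(0,1)$. Set

$$J=\lceil\log_2n\rceil,\qquad L=\ln\frac{5n^3}\beta,\qquad\eta=\frac{\epsilon}{3(J+1)^2},\qquad\Delta=\frac{1536\,(J+1)\,\kappa L}{\eta}.$$

The mechanism works in rounds. Each round has a public reference vector $r$ and a public budget $t$. It measures progress by the *profit*

$$\Pi_\Lambda(\lambda;u)=\max\Big\{\langle b,r\rangle-\Phi_\Lambda(b-\lambda;u)\ :\ b\in[0,1]^{\mathcal S},\ \sum_sb(s)\le t\Big\}.$$

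A state earns $r(s)$ per unit of mass sent and pays for the routing, and up to $\lambda(s)$ mass is absorbed at $s$ free of charge. We abbreviate $\Pi_\Lambda(u)=\Pi_\Lambda(0;u)$.

Within a round, the capacity is reduced to zero through the levels

$$\Lambda_k=\kappa t\,2^{-k}\quad(0\le k\le J),\qquad\Lambda_{J+1}=0.$$

Put $m_k=48\cdot2^k$, $\theta_k=\eta/(4\Lambda_k)$ and $\zeta=t/(4n^2)$. Let $\mathcal F_k$ be the set of vectors with at most $m_k$ nonzero entries, each in $\{\zeta,2\zeta,\dots,4n^2\zeta\}$. Then $|\mathcal F_k|\le(1+4n^3)^{m_k}\le e^{m_kL}$.

**The mechanism.**

1. Put $\sigma=n\kappa/\eta$. For each $s$, let $u(s)$ be $V(s)+\sigma L+\mathrm{Laplace}(\sigma)$, clipped to $[0,B]$.
2. For $q=0,\dots,J$, put $t=2^{J-q}$ and $\tau=2q\Delta$, and fix $r=u-\tau$ for this round. Then, for $k=0,\dots,J$:
   - Draw $\lambda\in\mathcal F_k$ with probability proportional to $\exp(\theta_k\,\mathrm{sc}(\lambda))$, where
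   $$\mathrm{sc}(\lambda)=\Pi_{\Lambda_{k+1}}(\lambda;u)-\Phi_{\Lambda_k}(\lambda;u).$$
   - Replace $u$ by the output of Lemma 3, applied with $\lambda$, $\Lambda=\Lambda_k$ and $m=m_k$.
3. Release $u$.

The next lemma shows that a level loses little profit when it lowers the capacity.

**Lemma 4 (One level).** *Suppose $V\le u\le V+2\sigma L$ at the start of level $k$. With probability at least $1-(n+2)e^{-L}$, the vector $u'$ at the end of the level satisfies $V\le u'\le u$ and*

$$\Pi_{\Lambda_{k+1}}(u')\ \ge\ \Pi_{\Lambda_k}(u)-\frac{1536\,\kappa tL}{\eta}.\tag{4.3}$$

*Proof.* We first exhibit a candidate with a high score. Take $b$ and a routing that attain $\Pi_{\Lambda_k}(u)$. By Lemma 1(c), we may replace the routing by the expected counts of a stationary rule started from $b$, without increasing its cost or loads. The trajectories of this rule define a measure of mass at most $t$ on finite sequences of states.

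If $k<J$, let $C$ be the set given by Lemma 2 with $x=t2^{-k-1}$. If $k=J$, let $C=\mathcal S$. In both cases $|C|\le m_k$. Cut each trajectory when it first arrives in $C$, before it acts or exits there. Let $\mu(i)$ be the mass cut at $i$.

The initial pieces, together with the uncut trajectories, form a routing of $b-\mu$. Its load is zero on $C$. At a state $j\notin C$, mass at most $x$ arrives before being cut, and by the strong Markov property this mass makes at most $\kappa x$ visits to $j$. All loads are therefore at most $\Lambda_{k+1}$.

The final pieces are the trajectories of the same rule started from $\mu$. They form a routing of $\mu$ with loads at most $\Lambda_k$. The costs of the two routings add up to the original cost.

Round each $\mu(i)\le t$ down to a multiple of $\zeta$. Call the result $\lambda^*\in\mathcal F_k$, and put $\rho=\mu-\lambda^*$. Adding exit mass $\rho$ to the first routing makes it a routing of $b-\lambda^*$, at extra cost $\langle\rho,u\rangle$. Starting the second routing from $\lambda^*$ rather than $\mu$ saves at least $\langle\rho,V\rangle$, by linearity and Lemma 1(a). Since $\Lambda_k\ge\kappa t/(2n)$, the net increase is

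$$\langle\rho,u-V\rangle\le m_k\,\zeta\cdot2\sigma L=\frac{m_k\kappa tL}{2n\eta}\le\frac{m_kL}{\theta_k}.$$

Hence $\mathrm{sc}(\lambda^*)\ge\Pi_{\Lambda_k}(u)-m_kL/\theta_k$.

Except with probability $e^{-L}$, the sampled $\lambda$ scores within $2m_kL/\theta_k$ of the maximum. Except with further probability $(n+1)e^{-L}$, the conclusions of Lemma 3 hold.

If $(f,e)$ routes $b'-\lambda$, then $(f,e+\lambda)$ routes $b'$. Together with $u'\le u$, this gives

$$\Pi_{\Lambda_{k+1}}(u')\ \ge\ \Pi_{\Lambda_{k+1}}(\lambda;u)-\langle\lambda,u'\rangle\ \ge\ \mathrm{sc}(\lambda)-\frac{5m_kL}{\theta_k}\ \ge\ \Pi_{\Lambda_k}(u)-\frac{8m_kL}{\theta_k}.$$

Finally, $8m_kL/\theta_k=32\,m_k\Lambda_kL/\eta=1536\,\kappa tL/\eta$. ∎

**Theorem 1 (Private release of all optimal values).** *The mechanism is $\epsilon$-differentially private on $\mathcal M$. For every $M\in\mathcal M$, with probability at least $1-\beta$, its output satisfies*

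$$0\ \le\ u(s)-V_M(s)\ \le\ 10^4\,\frac{\kappa}{\epsilon}\,\big(\lceil\log_2n\rceil+1\big)^4\ln\frac{5n^3}{\beta}\qquad\text{for all }s\in\mathcal S.\tag{4.4}$$

*Proof.* *Privacy.* At all times, $u$ and $r$ are functions of earlier private outputs, and $u\in[0,B]^{\mathcal S}$. By Lemma 1(b), the vector $V$ changes by at most $n\kappa\,d(M,M')$ in $\ell_1$, so step 1 is $\eta$-differentially private. By the same lemma, each score changes by at most $(\Lambda_{k+1}+\Lambda_k)\,d(M,M')\le2\Lambda_k\,d(M,M')$. Each selection is therefore $\eta$-differentially private, as is each pricing step. None of these statements requires $u\ge V$. There are $1+2(J+1)^2\le3(J+1)^2$ steps in all.

*The good event.* After step 1, $V\le u\le V+2\sigma L$ except with probability $ne^{-L}$. The conclusion of Lemma 4 preserves these inequalities. Since $J+1\le n$, step 1 and all levels succeed except with probability

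$$\big(n+(J+1)^2(n+2)\big)e^{-L}\le3n^3e^{-L}\le\beta.$$

We work on this event.

*Each round halves the number of inaccurate states.* We claim that at the start of round $q$, at most $t=2^{J-q}$ states have $u(s)-V(s)>\tau=2q\Delta$. This holds for $q=0$, because $n\le2^J$.

Assume the claim for round $q$, and let $u$ and $\bar u$ be the vectors at its start and end. The set $\{s:r(s)>V(s)\}$ has at most $t$ elements. Send one unit from each of them under the optimal policy. The loads are at most $\kappa t=\Lambda_0$, so

$$\Pi_{\Lambda_0}(u)\ge\sum_s\big(r(s)-V(s)\big)_+.$$

At capacity zero, all mass must exit at once, so

$$\Pi_0(\bar u)\le\sum_s\big(r(s)-\bar u(s)\big)_+.$$

Summing (4.3) over the $J+1$ levels yields

$$\sum_s\Big[\big(r(s)-V(s)\big)_+-\big(r(s)-\bar u(s)\big)_+\Big]\le t\Delta.$$

Since $\bar u\ge V$, the summand equals $\big(\min\{r(s),\bar u(s)\}-V(s)\big)_+$. Since $r=u-\tau\ge\bar u-\tau$, it is at least $\big(\bar u(s)-\tau-V(s)\big)_+$. Thus at most $t/2$ states have $\bar u(s)-V(s)>\tau+2\Delta$, which is the claim for round $q+1$.

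The last round has $t=1$. After it, no state has error above $2(J+1)\Delta=9216\,(J+1)^4\kappa L/\epsilon$. ∎

The bound does not involve the number of actions. To release the action values $Q(s,a)=c(s,a)+\sum_{s'}p(s'\mid s,a)V(s')$ as well, insert an intermediate state for each pair $(s,a)$. This preserves the visit bound, and $B$ must now also bound $Q$.

## 5. Revisits as the Price of Privacy

The factor $\kappa/\epsilon$ in (4.4) is necessary for every terminating transition structure, and not only for a worst one.

**Theorem 2 (Lower bound).** *Fix transitions $p$ that satisfy case 1 of Definition 1, and let $\kappa$ be the smallest constant for which they do. Let $\mathcal M$ consist of all nonnegative costs with these transitions, and let $\epsilon\le1$. For every $\epsilon$-differentially private mechanism, there are costs and a state at which the error is at least $\kappa/(4\epsilon)$ with probability greater than $1/4$.*

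*Proof.* Let $G_\pi(s',s)$ be the expected number of visits to $s$ from $s'$ under $\pi$. Since $G_\pi(s',s)\le G_\pi(s,s)$, some deterministic policy $\pi$ and state $s$ have $G_\pi(s,s)=\kappa$. Put $h=\lfloor1/\epsilon\rfloor\ge1/(2\epsilon)$.

Let $c$ be zero on the actions of $\pi$ and $h\kappa$ on all other actions. Obtain $c'$ by adding $h$ to the cost of $(s,\pi(s))$. The values under $c$ are zero. The values under $c'$ are $hG_\pi(\cdot,s)$, because this vector solves (2.1). At $s$, the two values differ by $h\kappa$.

Suppose the error at $s$ is below $h\kappa/2$ with probability at least $3/4$ on both inputs. Then the event that the estimate exceeds $h\kappa/2$ has probability at most $1/4$ under $c$ and at least $3/4$ under $c'$. Privacy bounds the ratio of these probabilities by $e^{\epsilon h}\le e<3$, a contradiction. ∎

Theorems 1 and 2 determine the optimal error for each such structure up to a factor $O(\log^5n)$. We give three consequences of Theorem 1. In them, $\tilde O$ hides the logarithmic factors in (4.4).

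The first concerns a model estimated from confidential observations. Consider $H$ stages with costs in $[0,1]$. For each stage, state and action, the curator holds $N$ observed pairs of a cost and a next state. The empirical model uses their averages and frequencies.

**Corollary 1 (Empirical models).** *Under $\epsilon$-differential privacy for the replacement of one observation, all optimal values and action values of the empirical model can be released with error $\tilde O(H/(\epsilon N))$. For $H\ge2$ and $1/N\le\epsilon\le1$, error $\Omega(H/(\epsilon N))$ is necessary in the worst case.*

*Proof.* Take $\kappa=1$ and $B=H$. Replacing one observation moves the empirical model by distance at most $(2H+1)/N$. Apply Theorem 1 with parameter $\epsilon N/(2H+1)$.

For the lower bound, take a first-stage state with a single action. In one data set, all its observations have cost zero and lead to a state of value zero. In another, $\lfloor1/\epsilon\rfloor$ of them lead instead to a state of value $H-1$. The two values differ by $\lfloor1/\epsilon\rfloor(H-1)/N$, and the last paragraph of the proof of Theorem 2 applies. ∎

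For comparison, backward induction with Laplace noise adds error of order $H/(\epsilon N)$ at each of the $H$ stages, and so guarantees only $\tilde O(H^2/(\epsilon N))$.

The second consequence replaces minimization by summation. Consider a directed acyclic graph with a single sink. At each other vertex, a public and positive probability distribution $\pi$ is given on the outgoing arcs. Each arc $a$ has a confidential cost $c_a\ge0$. Define

$$Z(v)=\sum_{\text{paths }P\text{ from }v\text{ to the sink}}\ \prod_{a\in P}\pi_a\,e^{-c_a}.$$

The backward variables of a hidden Markov model have this form.

**Corollary 2 (Log-partition functions).** *All the quantities $\ln Z(v)$ can be released with error $\tilde O(1/\epsilon)$, under $\epsilon$-differential privacy for changes of the costs by at most one in $\ell_1$.*

The proof is in Appendix B. The third consequence is the deterministic special case left open by Fan et al. (2026).

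**Corollary 3 (Single-source distances).** *In a public connected undirected graph with confidential nonnegative weights, the distances from a fixed vertex to all others can be released with error $\tilde O(1/\epsilon)$, under $\epsilon$-differential privacy for changes of the weights by at most one in $\ell_1$.*

*Proof.* Each edge gives two actions, and the fixed vertex has a free terminating action. This is case 2 of Definition 1, with $\kappa=1$ and $B=\infty$. Neighboring weights give models at distance at most two. Apply Theorem 1 with parameter $\epsilon/2$. ∎

These guarantees concern values, and they cannot be extended to policies. Sealfon (2016) shows that a privately released route can be forced to exceed the optimal length by $\Omega(n)$, even in a deterministic model. The cost of the best plan can thus be published with polylogarithmic error in settings where every private plan is far from optimal.

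## 6. How Far Does the Principle Extend?

Theorem 1 settles the polynomial order of the error. It leaves three matters unresolved.

The first is computation. Each score is the value of a linear program, and the pricing step samples from a log-concave density. The selection step, however, ranges over exponentially many sets of exits. We do not know a polynomial-time mechanism with the same accuracy for random transitions.

The second is the logarithmic gap. The factor $\log^5n$ reflects a simple division of the privacy budget, and its constant is far too large for practical use. We make no claim that either is optimal.

The third is the class of recursions. With a single decision maker, restricting the loads can only raise the cost, and this is why every price in Lemma 3 remains an upper bound. In a two-player game, the opponent can steer trajectories around the chosen exits, and the argument fails. The result also does not close the gap between $n^{1/4}$ and $n^{1/3}$ for distances between all pairs of vertices, where each destination has its own Bellman equation. Whether the values of stochastic games admit polylogarithmic error is, in our view, the natural next question.

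---

# Appendices

## Appendix A: Proof of Lemma 2

The argument follows Jiang et al. (2020) and uses the stable lotteries of Cheng et al. (2019). For a sequence $\omega$, let $T_j(\omega)$ be the time of its first visit to $j$, or $\infty$ if there is none. Put $T_D=\min_{i\in D}T_i$, with $T_\emptyset=\infty$.

**Claim.** *Let $\nu'$ have total mass $w$, and let $k\ge0$ be an integer. There are a set $D$ of at most $k$ states and a set $G$ of sequences, with $\nu'(G)\ge w/2$, such that*

$$\nu'\big(G\cap\{T_j<T_D\}\big)\le\frac{2w}{k+1}\qquad\text{for every }j.$$

*For $k=0$, the set $G$ may be taken to contain all sequences.*

The case $k=0$ is immediate, so let $k\ge1$. Draw $j,i_1,\dots,i_k$ independently from any one distribution on states. By symmetry, for each fixed sequence, $T_j<\min_lT_{i_l}$ has probability at most $1/(k+1)$. The minimax theorem then supplies a random set $\mathbf D$ of at most $k$ states with

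$$\mathbb E\,\nu'\{T_j<T_{\mathbf D}\}\le\frac w{k+1}\qquad\text{for every }j.\tag{A.1}$$

For each $\omega$, let $\mathrm{med}(\omega)$ be a median of $T_{\mathbf D}(\omega)$. Each of the events $T_{\mathbf D}\le\mathrm{med}$ and $T_{\mathbf D}\ge\mathrm{med}$ has probability at least $1/2$. By averaging, some realization $D$ has $\nu'(G)\ge w/2$, where $G=\{T_D\le\mathrm{med}\}$.

If $\omega\in G$ and $T_j(\omega)<T_D(\omega)$, then $T_j(\omega)<\mathrm{med}(\omega)$. Thus $T_j(\omega)<T_{\mathbf D}(\omega)$ with probability at least $1/2$. Comparing with (A.1) proves the claim.

Now apply the claim in stages $l=0,1,\dots$, with $k_l=\lfloor8(t/x)(2/3)^l\rfloor$, each time to the sequences not contained in an earlier $G$. The mass that remains at stage $l$ is at most $t2^{-l}$. The process ends at the first stage with $k_l=0$, when all remaining sequences are taken.

Let $C$ be the union of the chosen sets. Then $|C|\le\sum_lk_l\le24t/x$, and for every $j$,

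$$\nu\{T_j<T_C\}\le\sum_l\frac{2t\,2^{-l}}{k_l+1}\le\frac x4\sum_{l\ge0}\Big(\frac34\Big)^l=x.\qquad∎$$

## Appendix B: Proof of Corollary 2

Put $F=-\ln Z$, so that $F=0$ at the sink. At any other vertex, the Gibbs variational formula gives

$$F(v)=\min_q\Big\{\mathrm{KL}(q\,\|\,\pi)+\sum_aq_a\big(c_a+F(\mathrm{head}(a))\big)\Big\},\tag{B.1}$$

where $q$ ranges over distributions on the arcs leaving $v$.

Build a model with one state for each vertex and one for each arc. The state of arc $a$ has a single action, which costs $c_a$ and moves to the head of $a$. The sink terminates at no cost. Any other vertex has one action for each distribution $q$ whose entries are multiples of $1/R$. This action has the public cost $\mathrm{KL}(q\,\|\,\pi)\ge0$ and moves to arc $a$ with probability $q_a$. The model is acyclic, so $\kappa=1$.

It remains to bound the effect of the grid, uniformly in the costs. Given any $q$, round its entries down to the grid and place the remaining mass on an arc that minimizes $c_a+F(\mathrm{head}(a))$. The sum in (B.1) does not increase. By uniform continuity, the divergence increases by at most some $\omega(R)$ that does not depend on $c$ and tends to zero as $R\to\infty$.

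By backward induction, the value of each vertex lies between $F(v)$ and $F(v)+n\,\omega(R)$, where $n$ is the number of states. Choose $R$ with $n\,\omega(R)\le1/\epsilon$ and apply Theorem 1, whose bound does not depend on the number of actions. ∎
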